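\documentclass[a4paper,10pt,fleqn]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\def\bC{\mathbb C}\def\bE{\mathbb E}\def\cE{\mathcal E}\def\cG{\mathcal G}
\def\cK{\mathcal K}\def\cT{\mathcal T}\def\ud{\mathrm d}
\def\tr{\operatorname{tr}}\def\diag{\operatorname{diag}}\def\Frob{\mathrm{Frob}}
\def\leq{\leqslant}\def\geq{\geqslant}\def\epsilon{\varepsilon}
\def\eqdef{\stackrel{.}{=}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}

\title[Orthogonal descent paths]{Orthogonal descent paths\\
Linear average complexity, up to logarithms,\\ for solving polynomial systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 68Q25; Secondary 65H10, 65H20, 60B20}

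\begin{document}

\begin{abstract}
Is finding a root of a random polynomial system much harder than reading the system? Consider $n$ Gaussian homogeneous equations in $n+1$ complex variables, of degrees between $2$ and $D$, with $N$ coefficients in all. We compute a certified approximate root with $N(\log nD)^{O(1)}$ operations on average. No relation between $n$ and the degrees is assumed, and the degrees need not be equal. This improves upon Lairez's $O(n^6D^4N)$ bound. For quadrics, $n^9$ becomes $n^3(\log n)^{O(1)}$.

For small degrees, we replace numerical continuation by polylogarithmically many least-squares steps in mutually orthogonal directions. The variables used up by these steps are recovered by Newton's method in norms adapted to the Jacobian matrix. For large degrees, we use continuation and skip most monomials at each step.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

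The 17th problem of Smale (1998) asks for an algorithm that finds an approximate zero of a random square polynomial system in average polynomial time. It was solved by Beltrán and Pardo (2009), Bürgisser and Cucker (2011) and Lairez (2017). The next question is how close the running time can be to the input size $N$. Lairez (2020) reached $N^{1+o(1)}$ when the number of variables and the degree both tend to infinity. When one of them is fixed, his bound is a higher power of $N$: it is $N^3$ for quadrics. This article proves a bound that is linear in $N$, up to logarithms, for every number of variables and every list of degrees at least $2$.

\subsection{State of the art}

Let $F=(F_1,\dots,F_n)$ be a system of homogeneous polynomials on $\bC^{n+1}$, of degrees $d_1,\dots,d_n\geq2$. Let $D\eqdef\max_l d_l$ and $N\eqdef\sum_l\binom{n+d_l}{n}$, so that $N\geq n^3/2$. The input follows Kostlan's distribution, which we scale so that the $F_l$ are independent centered Gaussian polynomials with
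\[ \bE\big[F_l(x)\overline{F_l(y)}\big]=\tfrac1n\langle x,y\rangle^{d_l}. \]
Averages are taken over the input and the random choices of the algorithm.

\subsubsection{Continuation}
The linear homotopy of Beltrán and Pardo (2011) costs $O(nD^{3/2}N^2)$ operations on average. Armentano, Beltrán, Bürgisser, Cucker and Shub (2016) lowered this to $O(nD^{3/2}N^{3/2})$, which is $n^{11/2}$ for quadrics. Rigid continuation paths (Lairez 2020) give $O(n^6D^4N)$. They have since been applied to structured systems (Bürgisser, Cucker and Lairez 2023; Jones, Lee and Rodriguez 2026). Cucker, Ergür and Tonelli-Cueto (2022) showed that linear paths also need only polynomially many steps in $n$ and $D$ when the step size is based on the sup-norm. All these bounds exceed $N$ by at least a power of $n$ and a power of $D$.

\subsubsection{Descent}
Subag (2021) optimized Gaussian polynomials on the sphere by steps orthogonal to the current position. Montanari and Subag (2023, 2024) adapted this idea to real polynomial systems. For moderate degrees, they solve $n-O(\sqrt{n\log n})$ equations in $n$ variables, in polynomial time and with high probability. See Montanari and Subag (2026) for limits of Lipschitz algorithms.

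\subsection{Contribution}

We describe a randomized algorithm that computes an approximate zero with $O(N\log^C(nD))$ operations on average, for an absolute constant $C$ (Theorem~\ref{thm:main}). Its output is always correct.

The main case is $D\leq\log^2n$. We take Levenberg--Marquardt steps (Levenberg 1944; Marquardt 1963) of prescribed lengths, each orthogonal to all earlier ones. A step removes the residual, except along the small singular directions of the Jacobian matrix. It also adds an independent Gaussian matrix to the Jacobian, which spreads the remaining residual over other directions. The residual decreases geometrically (\S\ref{sec:descent}).

Every step uses up a variable, and a square system has none to spare. The central result, Proposition~\ref{prop:reg}, shows that near the end of the path the system is almost affine, and well conditioned, in the directions used long before. These variables can be used again. Only $O(\log\log n)$ equations are left, and we solve them by chance, running $n^{o(1)}$ trials side by side. Rectangular matrix multiplication evaluates $F$ for all trials at almost the cost of one (\S\ref{sec:complexity}).

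For $D\geq\log^2n$, few monomials matter at a typical point, and continuation with truncated evaluations is enough (\S\ref{sec:continuation}).

The constants, including $C$, are very large, and the result has no practical pretension. We do not know whether $O(N)$ is possible. Linear equations are excluded: with $D=1$, the same bound would mean solving a dense random linear system in nearly quadratic time.

\subsection{Notations and basic definitions}

We count arithmetic operations, comparisons, square roots and Gaussian samples on a Blum--Shub--Smale machine with random access to memory. We assume that $N$ is large.

\begin{description}[leftmargin=2em]
\item[$|-|$] Hermitian norm or operator norm. The Weyl norm is $\|-\|_W$.
\item[$P_E$, $A^\dagger$] orthogonal projector on $E$, pseudo-inverse of $A$.
\item[$c$, $C$] positive constants that may change from line to line; $u\asymp v$ means $cv\leq u\leq Cv$.
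\item[$\ell$, $L$] $\ell\eqdef\log n$, and $L$ is a fixed power of $\ell$ that may change from line to line.
\item[w.o.p.] with probability at least $1-n^{-A}$, for every fixed $A$ and large $n$.
\item[Gaussian of variance $s$] a vector, matrix or tensor with independent centered complex Gaussian entries of variance $s/n$.
\item[approximate zero] a point whose $i$th projective Newton iterate is, for every $i$, at least $2^{2^i-1}$ times closer than the point itself to one and the same zero.
\end{description}

We use four standard facts (see Vershynin 2018, and Janson 1997, Chapter~5, for the last).
\begin{enumerate}[(G1)]
\item If $g$ is Gaussian of variance $1$ and $\Theta\geq0$, then $g^*\Theta g$ is within relative error $s$ of $\frac1n\tr\Theta$, except with probability $2\exp(-c\min(s,s^2)\tr\Theta/|\Theta|)$.
\item Let $B_1,\dots,B_p$ be matrices, $p\leq4$. The supremum of a Gaussian $p$-linear form of variance $1$ on the product of the ellipsoids $B_i(\text{unit ball})$ is w.o.p.\ at most $\ell n^{-1/2}\sum_i\|B_i\|_\Frob\prod_{j\neq i}|B_j|$. This is Chevet's bound, from the Sudakov--Fernique inequality and concentration. It also holds for symmetrized forms and, by polar decomposition and Jensen's inequality, for a uniform unitary matrix of size at least $n/2$.
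\item A $p\times q$ Gaussian matrix $G$ of variance $1$, with $p\geq2q$, has $\bE(G^*G)^{-1}=\frac n{p-q}I$. Its least singular value is at least $c\sqrt{p/n}$, except with probability $e^{-cp}$. If $p=q$ and $B$ is fixed, that of $B+G$ is at least $s/\sqrt n$, except with probability $p^2s^2$.
\item A polynomial $P$ of degree $d$ in Gaussian variables has $\|P\|_{L^2}\leq C^d\|P\|_{L^1}$.
\end{enumerate}

\section{Numerical continuation}\label{sec:continuation}

This section treats large degrees. It also gives the method that we use when a faster one fails.

\subsection{Certification and sup-norm}

For a unit vector $x$ and $v\in x^\perp$, let
\[ F_x(v)\eqdef\diag(d_l^{-1/2})F(x+v),\qquad \kappa(F,x)\eqdef\|\ud F_x(0)^{-1}\|_\Frob. \]
By the projective $\alpha$-theorem and the higher derivative estimate (Shub and Smale 1993; Bürgisser and Cucker 2013, Chapter~16), there is an absolute constant $c$ such that $x$ is an approximate zero whenever
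\begin{equation}\label{eq:test}
 D^{3/2}\|F\|_W\,\kappa(F,x)^2\,|F(x)|\leq c .
\end{equation}
We then say that $x$ is \emph{certified}. This test and a Newton step both cost $O(N)$.

\begin{lemma}\label{lem:sup}
For every $A$ there is $C$ such that the event $\cE\eqdef\{\sup_{|x|=1}|F(x)|\leq C\sqrt{\log D}\}$ has probability at least $1-D^{-3An}\geq1-N^{-A}$. On $\cE$, $\|F\|_W^2\leq C^2N\log D$.
\end{lemma}
\begin{proof}
By Bernstein's inequality on great circles, the supremum is at most twice the maximum over a net of $(CD)^{2n+2}$ points. At each point, $|F(x)|^2\geq s$ has probability at most $2^ne^{-ns/2}$. Lastly, $\|F_l\|_W^2$ is $\binom{n+d_l}n$ times the mean of $|F_l|^2$ on the sphere.
\end{proof}

\subsection{Linear paths}

Beltrán and Pardo (2011) sample a Kostlan system $G$ with a uniformly chosen zero $\zeta_0$; see also Bürgisser and Cucker (2013, Chapter~17). Each $G_l$ is a Kostlan polynomial plus the product of $\langle x,\zeta_0\rangle^{d_l-1}$ and a linear form. We do not expand this product, so sampling costs $O(N)$. Let $F_t\eqdef\cos t\,G+\sin t\,F$, let $\zeta_t$ be the continuation of $\zeta_0$, and let $\kappa_t\eqdef\kappa(F_t,\zeta_t)$. For each $t$, the point $\zeta_t$ is uniform in projective space and $\kappa_t$ is distributed as $\|B^\dagger\|_\Frob$, where $B$ is $n\times(n+1)$ Gaussian of variance $1$. Now $\|B^\dagger\|_\Frob^2$ is the sum of the inverse squared distances from each row to the span of the others. Each term is $n$ divided by a Gamma variable of shape $2$. Hence
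\begin{equation}\label{eq:kappa}
 \bE[\kappa_t^3]\leq Cn^3 .
\end{equation}

Given $b\geq1$, the procedure $\mathrm{NC}(b)$ starts at $t=0$ and $x=\zeta_0$. It repeatedly increases $t$ by $c/(n\sqrt D\,b^2\kappa(F_t,x)^2)$ and applies a Newton step. At $t=\pi/2$, it applies Newton steps until $x$ is certified. The use of the sup-norm below follows Cucker, Ergür and Tonelli-Cueto (2022).

\begin{proposition}\label{prop:nc}
If $|F|,|G|\leq b$ on the unit sphere, then almost surely $\mathrm{NC}(b)$ performs at most $1+Cn\sqrt D\,b^2\int_0^{\pi/2}\kappa_t^2\,\ud t$ continuation steps and $O(\log\log(Nb(1+\kappa_{\pi/2})))$ final steps. Moreover $\sup_t\kappa_t\leq Cn\sqrt D\,b^2(1+\int_0^{\pi/2}\kappa_t^3\,\ud t)$. The continuation steps tolerate errors $c(nDb(1+\kappa_t))^{-3}$ in the values of $F_t$ and $\ud F_t$.
\end{proposition}
\begin{proof}
Let $b'\eqdef\sqrt n\,b$. For $v\perp x$, we have $|F_l(x+v)|\leq b(1+|v|^2)^{d_l/2}$. Cauchy's estimates with radius $d_l^{-1/2}$ give $|\ud F_x(v)|\leq Cb'$ and $|\ud^2F_x(v)|\leq C\sqrt Db'$ for $|v|\leq D^{-1/2}$, and likewise for $G$. With Euler's relation, it follows that $1/\kappa(F_t,x)$ is $Cb'$-Lipschitz in $t$ and $C\sqrt Db'$-Lipschitz in $x$.

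Assume that $|(F_t)_x(0)|\leq c/(\sqrt Db'\kappa^2)$, where $\kappa=\kappa(F_t,x)$. During the next increment of $t$, this stays true up to a constant factor. If $c$ is small, Kantorovich's theorem gives a unique zero within $O(c)/(\sqrt Db'\kappa)$ of $x$. By continuity it is $\zeta_t$, and so $\kappa/2\leq\kappa_t\leq2\kappa$ during the increment. The Newton step leaves a residual $O(c^2)/(\sqrt Db'\kappa^2)$. This restores the assumption, with room for the stated errors. The comparison of $\kappa_t$ with $\kappa$ gives both integral bounds, and quadratic convergence bounds the number of final steps.
\end{proof}

\subsection{Large degrees}

\begin{proposition}\label{prop:large}
Fix $A$ and assume $D\geq\ell^2$. There is an algorithm of average cost $O(N\log^C(nD))$ that finds a certified point, except with probability $(nD)^{-A}$.
\end{proposition}
\begin{proof}
Run $\mathrm{NC}(C\sqrt{\log D})$. Give up if the computed $\kappa$ exceeds $(nD)^{A+10}$, or after $C\log\log N$ final steps. By Lemma~\ref{lem:sup}, Proposition~\ref{prop:nc} and \eqref{eq:kappa}, this has probability $o((nD)^{-A})$. There are never more than $(nD)^C$ steps, so the event that the sup-norm bound fails adds nothing significant to the average cost.

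In continuation steps, we discard monomials of $F$ and of the Kostlan part of $G$. At a fixed unit vector $x$, the monomial $x^\alpha$ contributes $\frac1n\binom{d_l}{\alpha}|x^\alpha|^2$ to the variance of $F_l(x)$. Up to the factor $\frac1n$, these weights form a multinomial distribution.

If $D\geq n^{10}$, keep the $\alpha$ with $\big|\alpha_i-d_l|x_i|^2\big|\leq\sqrt D\log D$ for $1\leq i\leq n$. By Hoeffding's inequality, the discarded weight is at most $2ne^{-2\log^2D}$. The continuation steps cost on average
\[ \sqrt D\,(n\log D)^C(3\sqrt D\log D)^n\leq C(D/n)^n\log^{C+1}D\leq CN\log^{C+1}D. \]

If $D\leq n^{10}$, let $I$ index the larger half of the coordinates of $x$. Give up if $\sum_{i\in I}|x_i|^2<0.8$. For a uniform point this sum concentrates at $(1+\log2)/2>0.84$, with exponential tails in $n$. A union bound over $(nD)^C$ equally spaced times shows that giving up is negligible. When $d_l>D/2$, keep the monomials of degree at least $0.7d_l$ in the variables of $I$. Evaluate the other equations exactly. The discarded weight is at most $e^{-cD}$. Counting by stars and bars, with the hypergeometric tail bound, shows that at most $nNe^{-c\min(n,D)}$ monomials are kept. Since $\min(n,D)\geq\ell^2$, all continuation steps together cost $o(N)$.

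In both cases, the discarded part and its first derivatives have variance $(nD)^{-A'}$ at $x$, for every fixed $A'$. The same holds at distance $N^{-C}$ from $x$. There are at most $(2D)^{Cn}$ possible truncations, and a net of mesh $N^{-C}$ has $\exp(O(n^2\log D))$ points. A union bound, and the bound on the Weyl norm between net points, make the error smaller than the tolerance of Proposition~\ref{prop:nc} at all points at once, except with negligible probability.
\end{proof}

\section{Orthogonal descent}\label{sec:descent}

From here to the end of \S\ref{sec:implementation}, we assume $D\leq\ell^2$. This section defines the descent, shows that the residual decreases (Proposition~\ref{prop:descent}), and bounds the effect of discarding variables (Lemma~\ref{lem:noamp}).

\subsection{The path}

Let $\bar d$ be the mean of the numbers $d_l-1$. The squared step lengths are
\[ \tau_j\eqdef\ell^{-20}\beta^{\max(0,j-j_*)},\qquad j_*\eqdef\lceil C_0\bar d\,\ell^{20}\rceil, \]
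and $s_j\eqdef\sum_{i<j}\tau_i$. For $0\leq i\leq4$, let $t_i$ be the first $j$ with $n\tau_j\leq k_i$, where
\[ k_0\eqdef e^{\log^4\ell},\quad k_1\eqdef k_2^{100},\quad k_2\eqdef\ell^a,\quad k_3\eqdef C_3\log k_1,\quad k_4\eqdef1/k_1. \]
Thus $j_*<t_0<\dots<t_4\leq\ell^{23}$. Let $k\eqdef\lceil C_4\log k_1\rceil$ and $M\eqdef\lceil e^{\log^3\ell}\rceil$. The constants $C_0$, $1/(1-\beta)$, $a$, $C_3$, $C_4$ are large and are chosen in this order. In particular $t_4-t_1\leq k/4$. The exponents hidden in $L$ do not depend on $a$.

The descent depends on a subspace $W\subset\bC^{n+1}$ of dimension at most $M^2$, which will contain the points examined in earlier attempts. We condition on the \emph{past}, that is, the coefficients of $F$ of degree at most $1$ in the coordinates of $W^\perp$. The other coefficients keep their Gaussian law. If at least half of the equations are quadrics, we add a condition to $\cE$: for all unit $y$, the rows of $\ud^2F(y,-)$ given by the quadrics have total squared norm at least $n/2$. By (G1) and a net, it fails with probability $e^{-cn}$. We assume that $\cE$ has probability at least $1-e^{-\sqrt n}$ given the past.

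Identify $W^\perp$ with a fixed space $\bC\oplus X$ by a uniformly random isometry, the \emph{frame}, and let $x_0\eqdef(1,0)$. For $z\in X\oplus W$, let
\[ f_l(z)\eqdef\lambda_lF_l(x_0+z),\qquad \xi_l(s)\eqdef\lambda_l^2(1+s)^{d_l}, \]
with $\lambda_l>0$ such that $\xi_l''(s_\infty)=1$. On $X$, the covariance of $f_l$ is $\frac1n\xi_l(\langle z,z'\rangle)$. On $\cE$, the derivatives of $f$ of order at most $4$ are bounded by $L$ for $|z|\leq\sqrt{s_\infty}+\ell^{-4}$. Let $\Omega_j\eqdef\diag(\xi_l''(s_j)^{-1/2})$ for $j<j_*$, and $\Omega_j\eqdef I$ afterwards. These weights decrease with $j$.

The state is a point $z_j$, a space $X_j$ of free variables and a space $R_j$ of active equations. We put
\begin{align*}
 A_j&\eqdef P_{R_j}\Omega_j\,\ud f(z_j)|_{X_j}, & r_j&\eqdef P_{R_j}\Omega_jf(z_j),\\
 A_j^-&\eqdef P_{R_j}\Omega_j\,\ud f(z_{j-1})|_{X_j}, & h_j&\eqdef P_{R_j}\Omega_j\big(f(z_{j-1})+\ud f(z_{j-1})v_{j-1}\big),
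\end{align*}
where $v_j\eqdef z_{j+1}-z_j=\sqrt{\tau_j}\,e_j$ and $|e_j|=1$. Let $V_j$ be the span of $e_0,\dots,e_{j-1}$. A \emph{seed}, denoted $\sigma$ or $\sigma'$, is a new Gaussian vector of variance $n^{-60}$. Seeds give a density to the solutions of linear systems, which we need in \S\ref{sec:regularity}.

\begin{algo}[Descent]\label{algo:descent}
\emph{Input:} $F$ and $W$. \emph{Output:} the path $z_0,\dots,z_{t_4}$.

Start from $z_0=0$, $X_0=X$ and $R_0=\bC^n$. For $0\leq j<t_4$, compute $v_j\in X_j$ as follows, and give up if an instruction cannot be carried out.
\begin{enumerate}[(a)]
\item \emph{Ordinary step} ($j<t_3$, $j\neq t_1$). By bisection, round to $\mu_j\in n^{-30}\mathbb Z$ the solution $\mu\in[n^{-2},n]$ of $|A_j^*(A_jA_j^*+\mu^2)^{-1}r_j|^2=\tau_j$. Solve
\begin{equation}\label{eq:lm}
 \mu_jp+A_jq=r_j+\sigma,\qquad A_j^*p-\mu_jq=\sigma',
\end{equation}
and let $e_j\eqdef-q/|q|$.
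\item \emph{Random step} ($j=t_1$). Choose $\Xi:R_j\to\bC^{t_1}$ with orthonormal rows, as a function of $R_j$ and $h_j$, the last row being $h_j^*/|h_j|$. For $1\leq i\leq k$, solve the square system $A_j^*u_i=\sigma$, $\Xi u_i=\mathbf e_i+\sigma'$, where $\mathbf e_i$ is the $i$th basis vector. Let $S$ be the span of the $u_i$. Then solve \eqref{eq:lm} with $\mu_j=\tau_j$ and right-hand sides $\sigma$ and $n^{30}\sigma'$, and let $e_j\eqdef-q/|q|$.
\item \emph{Last steps} ($j\geq t_3$). Add to $-A_j^\dagger r_j$ a vector of $\ker A_j$ so that the sum $v_j$ has squared norm $\tau_j$.
\end{enumerate}
Let $X_{j+1}\eqdef X_j\cap e_j^\perp$ and $R_{j+1}\eqdef R_j$, with the following changes. To \emph{remove} a space means to intersect with its orthogonal complement.
\begin{itemize}
\item After step $t_0$, remove $\ud f(z_{t_0})W$ from the equations. Call the result $\bar R$.
\item After step $t_1$, remove $S$ from the equations.
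\item After step $t_2$, remove $\ud f(z_{t_2})U$ from the equations, where $U\eqdef V_{t_1}\cap z_{t_1}^\perp$. Then make $A^-_{t_2+1}$ square by removing from the variables a subspace $Y$ of its kernel.
\item Before step $t_3$, add $Y$ back to the variables.
\end{itemize}
\end{algo}

If needed, we remove further equations at $t_0$ and $t_2$, so that the dimension drops by exactly $\dim W$ and $\dim U$. Proposition~\ref{prop:reg}\ref{it:D} will show that w.o.p.\ this is not needed. We have $\dim Y=k-(t_2-t_1)-2\geq k/2$.

Seeds and rounding change the quantities below by $O(n^{-20})$, and we omit such errors. In particular $A_{t_1}^*S=0$ and $S\perp h_{t_1}$, up to these errors.

\subsection{Gaussian structure}

\begin{lemma}\label{lem:frame}
The point $x_*\eqdef x_0+z_{t_0}$ is uniform on a sphere of $W^\perp$. It is independent of $f|_X$, the seeds and the coefficients of $F$ that involve $W$. Given all these and $x_*$, the frame is uniform among the isometries that map $(1,z_{t_0})$ to $x_*$. W.o.p., $|\ud f(z_{t_0})y|\geq|y|/L$ for all $y\in W$.
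\end{lemma}
\begin{proof}
By unitary invariance, $f|_X$ is independent of the frame. The point $z_{t_0}\in X$ depends only on $f|_X$ and the seeds, and its norm is deterministic. This gives the claims on distributions.

If half of the degrees are at least $3$, the corresponding rows of $\ud F(x_*)|_W$ are Gaussian given the past, and we use (G3). Otherwise we use the quadrics. On $\cE$, the matrix $\ud^2F(y,-)|_{W^\perp}$ formed by their rows has Frobenius norm at least $c\sqrt n$ and operator norm at most $L$. Concentration on the sphere and a net of $W$ conclude.
\end{proof}

From now on we also condition on $x_*$ and on the coefficients that involve $W$. Then $\ud f(z_{t_0})|_W$ and $\bar R$ are deterministic, and the law of $f|_X$ is unchanged.

Let $c_i\eqdef\langle z,e_i\rangle$. Step $j$ depends only on the coefficients of $f|_X$ of degree at most $1$ in $V_j^\perp$. By induction, the other coefficients are independent Gaussian variables given these. Once $e_j$ is chosen, we sort them by their degree in $V_{j+1}^\perp$. Those of degree $0$ form a polynomial vector $\phi_j(c_0,\dots,c_j)$ divisible by $c_j^2$. Those of degree $1$ form matrices defined on $V_{j+1}^\perp$, which we extend to $X$ with independent Gaussian columns. In this way we obtain a polynomial matrix $\hat J(c):X\to\bC^n$ such that, with $c_{<j}\eqdef(c_0,\dots,c_{j-1},0,\dots)$,
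\begin{align}
 \ud f\big(\textstyle\sum_{i<j}c_ie_i\big)&=\hat J(c_{<j})\quad\text{on }X\cap V_j^\perp,\label{eq:ideal}\\
 f\big(\textstyle\sum_ic_ie_i\big)&=f(0)+\textstyle\sum_j\big(c_j\hat J(c_{<j})e_j+\phi_j(c)\big).\label{eq:expansion}
\end{align}
The conditional law of the new coefficients does not depend on what came before. Therefore $\hat J$ and the $\phi_j$ are independent and Gaussian, and the entries of $\hat J$ are independent, with covariance $\frac1n\xi_l'(\langle c,c'\rangle)$ in row $l$. Let $\hat J_j$ be the value of $\hat J$ at $z_j$.

Since $\xi_l''(s)\geq(1-D(s'-s))\xi_l''(s')$ for $s\leq s'$, we get, for $j\geq1$,
\begin{equation}\label{eq:markov}
 A_j=A_j^-+\sqrt{\tau_{j-1}}\,\Lambda_j^{1/2}G_j,\qquad r_j=h_j+\nu_j .
\end{equation}
Here $1-CD\tau_j\leq\Lambda_j\leq1$, the matrix $G_j$ is Gaussian of variance $1$, and $\nu_j=P_{R_j}\Omega_j\phi_{j-1}(z_j)$ has covariance between $\tau_j^2/3n$ and $2\tau_j^2/n$. Both are independent of each other and of the earlier steps. The matrices $\hat J_j$ have increments of the same form for $j>j_*$. The random step does not look at $\nu_{t_1}$. We therefore move the projection of $\nu_{t_1}$ from $h_{t_1+1}$ to $\nu_{t_1+1}$, and \eqref{eq:markov} remains true.

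\subsection{Resolvents}

For a linear map $A$ and $\omega>0$, let
\[ \Phi_\omega(A)\eqdef\omega(AA^*+\omega^2)^{-1},\quad \Phi_\omega(A;g)\eqdef g^*\Phi_\omega(A)g,\quad m_\omega(A)\eqdef\tfrac1n\tr\Phi_\omega(A), \]
where $g$ is first projected on the target space of $A$. We have
\begin{equation}\label{eq:var}
 \Phi_\omega(A;g)=\min_{g=Aw+h}\Big(\omega|w|^2+\frac{|h|^2}\omega\Big)=\max_u\frac{|\langle g,u\rangle|^2}{\omega|u|^2+|A^*u|^2/\omega}.
\end{equation}
So removing equations decreases $\Phi_\omega(A;g)$, and removing variables increases it. Removing one of either changes $m_\omega$ by at most $1/n\omega$. Multiplying $\omega$ by $e^s$ changes $\Phi_\omega$ by a factor at most $e^{|s|}$.

The next lemma uses the method of characteristics from random matrix theory; see von Soosten and Warzel (2019).

\begin{lemma}\label{lem:flow}
Let $A$ be a fixed matrix whose two dimensions are at most $n$ and differ by at most $\iota$, with $\iota\geq1$. Let $A'=A+\sqrt\tau\Lambda^{1/2}G\Lambda'^{1/2}$, where $G$ is Gaussian of variance $1$ and $1-\theta\leq\Lambda,\Lambda'\leq1$. Define $\omega'$ by $\omega'=\omega+\tau m_{\omega'}(A)$. Assume $\tau,\omega'\leq K\omega$ and $\theta+\iota/n\omega\leq\epsilon\leq cK^{-4}$. Then, for each fixed $\Theta\geq0$,
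\[ \tr\big(\Theta\,\Phi_\omega(A')\big)=e^{O(K^4\epsilon)}\tr\big(\Theta\,\Phi_{\omega'}(A)\big), \]
except with probability $4\exp(-n\omega\epsilon^2/2K)$.
\end{lemma}
\begin{proof}
Since $m_{\omega'}/\omega'$ decreases, $\omega'$ is well defined and $\log\omega'$ is $1$-Lipschitz in $\log\omega$. Let $\bar m\eqdef m_{\omega'}(A)$. Replace $\sqrt\tau G$ by a Brownian motion of variance $s\in[0,\tau]$, and let $\omega_s\eqdef\omega'-s\bar m$. For a constant $\omega$, Itô's formula gives $Q\eqdef(AA^*+\omega^2)^{-1}$ the drift
\begin{equation}\label{eq:ito}
 \tfrac1n\tr(\Lambda Q)\,QA\Lambda'A^*Q-\tfrac1n\tr\big(\Lambda'(I-A^*QA)\big)\,Q\Lambda Q .
\end{equation}
Let $m\eqdef m_{\omega_s}(A_s)$. The drift of $\Phi_{\omega_s}(A_s)=\omega_sQ$ is then $(m-\bar m)(Q-2\omega_s^2Q^2)$, up to an error between $\pm C(\theta m+\iota/n\omega_s)Q$.

The martingale part of $\ud(g^*Qg)$ is $-2\Re\langle Qg,\ud A\,A^*Qg\rangle$. Moreover $2\omega_s|Qg||A^*Qg|\leq g^*Qg$. So $\log\tr(\Theta\Phi)$ has quadratic variation at rate at most $1/n\omega_s^2$. Its martingale part stays below $\epsilon$, for $\Theta$ and for $I$, except with the stated probability.

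Let $u\eqdef\log(m/\bar m)$. While $|u|\leq1$, the drift of $\log\tr(\Theta\Phi)$ is at most $(2|u|+C\theta)\bar m/\omega_s+C\iota/n\omega_s^2$ in absolute value. Since $\int_0^\tau\bar m\,\ud s/\omega_s\leq\log K$, Gronwall's lemma with $\Theta=I$ gives $|u|\leq CK^3\epsilon$. Integrating the drift for general $\Theta$ concludes.
\end{proof}

For $j_*<j\leq t_3$, let $\iota_j$ be $2M^2$ if $j\leq t_0+1$, then $\ell^{23}$ if $j\leq t_2+1$, and $j-t_2$ afterwards. It bounds the difference between the dimensions of $A_j$, and the number of rows and columns removed after step $j-1$. Here and in the next subsection, $A_{t_3}$ is taken before $Y$ is added back. Let
\[ \epsilon_j\eqdef(n\tau_j)^{-1/3}+CD\tau_j+\iota_j/n\tau_j . \]
The sum of the $\epsilon_j$ is as small as we wish when $C_3$ is large.

We apply Lemma~\ref{lem:flow} and (G1) with $\epsilon=\epsilon_j$, for all $\omega\geq c\tau_j$ at once, through a net of mesh $\epsilon_j$ in $\log\omega$. The failure probability at step $j$ is at most $C\exp(-c(n\tau_j)^{1/3})$. So the estimates hold w.o.p.\ up to $t_2$, and with probability $1-o(1)$ up to $t_3$.

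\subsection{Decay of the residual}

\begin{proposition}\label{prop:descent}
W.o.p.\ for $j_*\leq j\leq t_2$, and with probability $1-o(1)$ for $j_*\leq j\leq t_3$, the descent reaches $z_j$ and the following holds for all $\omega\geq c_0\tau_j$. The constants $c_0$, $c$ and $C$ do not depend on $\beta$.
\begin{enumerate}[(i)]
\item $m_\omega(A_j)\leq C$, and $m_\omega(A_j)\geq c$ if $\omega\leq\ell^{-10}$.
\item $|h_j|^2\leq C\tau_j^3$ and $\Phi_\omega(A_j;r_j)\leq C\tau_j^2$.
\item At an ordinary step, $c_0\tau_j\leq\mu_j\leq C\tau_j$ and $|r_j+A_jv_j|^2\leq C\tau_j^3$. At the random step, $|A_je_j|\leq C\tau_j$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Traces.} Let $j\leq j_*$ and $T\eqdef s_{j_*}$. The matrix $A_j$ is obtained by removing $j$ columns from $\Omega_j\hat J_j$, whose rows are Gaussian of variances $\Sigma_l=(1+o(1))(1+s_j)/(d_l-1)$. The Schur complement formula for the diagonal entries of $\Phi_\omega$, and (G1), give w.o.p.
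\[ m_\omega=\frac{1+o(1)}n\sum_l\frac1{\omega+\Sigma_lm_\omega}\qquad(\omega\geq\ell^{-30}). \]
Hence $m_\omega^2\leq2\bar d/(1+s_j)\leq2\ell^2$. For $\omega\leq1$ we get $m_\omega\geq1/(4\sqrt T)$. For $\omega\leq\ell^{-9}$, it follows that $\omega\leq\Sigma_lm_\omega$, so $m_\omega^2\asymp\bar d/(1+s_j)$. This is of order $1$ when $j\geq j_*/2$.

For $j>j_*$, Lemma~\ref{lem:flow} gives, inductively,
\[ m_\omega(A_j)=e^{O(\epsilon_j)}m_{\omega'}(A_{j-1}),\qquad\omega'\leq\omega+C\tau_j. \]
The lower bound on $m$ at step $j-1$ forces $\omega'\geq c_0\tau_{j-1}$ when $c_0$ is small. So we may iterate this relation back to $j_*$. Since $\sum\epsilon_j$ is small, (i) follows.

Singular values above $K\omega$ contribute at most $2m_{K\omega}/K$ to $m_\omega$. So (i) implies, for $\omega\leq\ell^{-10}$, that
\begin{equation}\label{eq:count}
 A_jA_j^*\text{ has at least $cn\omega$ eigenvalues below }(C\omega)^2 .
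\end{equation}

\emph{One ordinary step.} Drop the index $j\geq1$. Let $\psi(\mu)\eqdef\mu\Phi_\mu(A;r)$ and $q_\mu\eqdef A^*(AA^*+\mu^2)^{-1}r$. The function $\psi$ is concave in $\mu^2$, with derivative $|q_\mu|^2$, and $|r-Aq_\mu|^2=\psi(\mu)-\mu^2|q_\mu|^2$. By (G1), a Gaussian bound for the cross term, and Lemma~\ref{lem:flow},
\begin{equation}\label{eq:profile}
 \Phi_\mu(A;r)=e^{O(\epsilon)}\big(\Phi_\mu(A;h)+\vartheta\tau^2m_\mu\big),\qquad
 \Phi_\mu(A;h)\leq\frac{e^{O(\epsilon)}|h|^2}{\mu+\tau m_\mu/3},
\end{equation}
with $\frac13\leq\vartheta\leq2$. Here $\epsilon=\epsilon_j$ for $j>j_*$. For $j\leq j_*$ and $\mu\geq\ell^{-30}$, we can take $\epsilon=n^{-1/4}$: split off from the increment of $A$ a Gaussian matrix of variance $\tau/2$, and apply the lemma to it with $\theta=0$ and $K=L$.

Suppose that $m_\mu\leq m_+$, and that $m_\mu\geq m_-$ for the small values of $\mu$ used below. Let $\mu'\eqdef\tau m_-/10$ and $\mu\eqdef\mu'm_-/20m_+$. As $\mu\Phi_\mu(A;h)$ increases with $\mu$, \eqref{eq:profile} gives $\psi(\mu')-\psi(\mu)\geq2\tau\mu'^2-O(\epsilon)\psi(\mu')$. The bounds on $|h|$ proved inductively below make the last term smaller than $\tau\mu'^2$. By concavity $|q_\mu|^2>\tau$. So $\mu_j$ exists, and $\mu_j\geq\tau m_-^2/200m_+$. This fixes $c_0$.

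Suppose now that $|h|^2\leq\rho$, that $\bar\mu\eqdef(\rho m_-)^{1/3}\geq16\tau m_+$, and that $m_\mu\geq m_-$ for $\mu\leq\bar\mu$. We claim that
\begin{equation}\label{eq:contract}
 |r+Av|^2=\psi(\mu_j)-\tau\mu_j^2\leq(1+C\epsilon)\rho-\tfrac1{10}\tau\bar\mu^2 .
\end{equation}
If $\mu_j\geq\bar\mu$, the term $2\tau^2\mu_jm_+$ is at most $\tau\mu_j^2/8$, and the claim follows. If $\mu_j\leq\bar\mu$, this term is at most $\tau\bar\mu^2/8$, while $\rho\mu_j/(\mu_j+\tau m_-/3)\leq\rho-\tau\bar\mu^2/4$.

\emph{Iteration.} At step $0$, $A_0$ and $r_0$ are independent and Gaussian, with row variances $1/(d_l-1)$ and $1/d_l(d_l-1)$. W.o.p.\ $|q_1|^2\geq cD^{-3}>\tau_0$, so the step is defined, and $|h_1|\leq|r_0|\leq1$.

While $\bar\mu\geq16\tau m_+$ and $j\leq j_*$, each step lowers $\rho^{1/3}$ by $\tau m_-^{2/3}/40$, by \eqref{eq:contract}. For $j\leq j_*/2$, take $m_-=1/(4\sqrt T)$ and $m_+=2\ell$. The available decrease is of order $T^{2/3}$, which exceeds $1$ when $C_0$ is large. So we reach $\rho^{1/3}\leq\ell^2\tau$. From then on $m_\pm\asymp1$, and we reach $\rho=b\tau^3$ before $j_*$, for some constant $b$. For any constant $b'\geq b$ and $\beta$ close enough to $1$, \eqref{eq:contract} preserves the bound $|h_j|^2\leq b'\tau_j^3$ after $j_*$.

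At the random step, $q=-\Phi_\tau(A^*)g$ with $g$ Gaussian of variance $1$. By \eqref{eq:count} and (G1), $|q|^2\geq c/\tau$ and $|Aq|^2\leq C\tau$. So $|Ae|\leq C\tau$, and this step replaces $b$ by one larger constant $b'$, independent of $\beta$. Now (ii) follows from \eqref{eq:profile}. Lastly, $\tau\mu_j^2\leq\psi(\mu_j)\leq C\mu_j\tau^2$ bounds $\mu_j$.
\end{proof}

The description of the random step also gives, for any unit vector $u$ independent of its seeds,
\begin{equation}\label{eq:spread}
 |\langle u,e_{t_1}\rangle|\leq k_1^{-1/4}\quad\text{w.o.p.},
\end{equation}
because $\langle u,q\rangle$ has variance at most $1/n\tau^2$.

\subsection{The last steps}

\begin{lemma}\label{lem:last}
With probability at least $0.99$, the descent reaches $z_{t_4}$, the matrix $A_{t_4}$ is surjective, and $|A_{t_4}^\dagger|\leq n$.
\end{lemma}
\begin{proof}
Write $A_{t_3}=[A\ G]$, where $G$ is the block of the variables $Y$. This block was zero after step $t_2$ and has not been used since. So it is centered Gaussian, independent of $A$ and $r_{t_3}$, with column covariance $(1+o(1))\gamma I/n$ for some $\gamma\asymp\tau_{t_2}$.

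Let $\mu\eqdef ck/n$, and let $E$ be the spectral space of $AA^*$ for $[0,\mu^2]$. By Proposition~\ref{prop:descent}(i), $\dim E\leq k/4$ if $c$ is small. Given $g$, let $\Phi\eqdef\Phi_\mu(A;g)$ and $h\eqdef P_Eg$. Then $|h|^2\leq2\mu\Phi$ and $|A^\dagger(g-h)|^2\leq2\Phi/\mu$. By (G3), the shortest solution of $P_EGy=h$ has $\bE|y|^2\leq C|h|^2/\mu\gamma$. Given $P_EG$, the vector $P_{E^\perp}Gy$ has mean of norm at most $|h|$ and covariance at most $2\gamma|y|^2/n$. Hence $\bE|A^\dagger P_{E^\perp}Gy|^2\leq C|h|^2/\mu^2$. Together these vectors solve $Aw+Gy=g$, and we obtain
\[ \bE\,(A_{t_3}A_{t_3}^*)^{-1}\leq C\,\Phi_\mu(A)/\mu . \]

Let $\theta_j\eqdef\frac1n\tr(A_jA_j^*)^{-1}$, $u_j\eqdef|A_j^\dagger r_j|^2/\tau_j$ and $\eta\eqdef k_3/k$. The number $\eta$ is small when $C_4$ is large. We have shown that $\bE\theta_{t_3}\leq Cn/k$ and $\bE u_{t_3}\leq C\eta$. Let $\bar\theta\eqdef n/k\sqrt\eta$. Interpolate the increments \eqref{eq:markov} by Brownian motions, and stop when $\theta$ reaches $\bar\theta$ or $\sum u_j$ reaches $\frac12$.

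Until then the steps are defined, since $A_j$ has more columns than rows. For $j>t_3$ we have $h_j=0$, so $\bE u_j\leq2\tau_j\bar\theta$, and $\bE\sum u_j\leq C\sqrt\eta$. Removing $e_j$ replaces $A_jA_j^*$ by $A_jA_j^*-r_jr_j^*/\tau_j\geq(1-u_j)A_jA_j^*$. All removals together thus multiply $\theta$ by at most $2$. By \eqref{eq:ito} with $\omega=0$, the drift of $\theta$ is at most $\bar\theta\theta$, during a total time $O(\sqrt\eta/\bar\theta)$. By the maximal inequality for supermartingales, we stop with probability $O(\sqrt\eta)$. Otherwise $|A_{t_4}^\dagger|^2\leq n\bar\theta\leq n^2$.
\end{proof}

\subsection{Discarded columns}

Removing one column may multiply $\Phi_\omega(A;g)$ by a constant. Over the whole descent, this could amount to a power of $n$. It does not, because the residual quickly forgets any fixed direction.

\begin{lemma}\label{lem:noamp}
W.o.p., $\Phi_\omega(A_t;\hat J_te_i)\leq L\tau_i$ for all $j_*<t\leq t_2$, $i<t$ and $\omega\geq\tau_t$.
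\end{lemma}
\begin{proof}
The vector $(\hat J_t-\hat J_i)e_i$ is made of the added Gaussian columns. It is independent of $A_t$ and has covariance at most $L\tau_i/n$, so (G1) handles it. It remains to treat $g\eqdef\hat J_ie_i$, which is known after step $i$. Let $i'\eqdef\max(i,j_*)$. Let $\Psi_j$ be the supremum of $\tau_i$ and of all $\Phi_\omega(A_{j'}^-;g)$ with $i'<j'\leq j$ and $\omega\geq c_0\tau_{j'-1}$. By Lemma~\ref{lem:flow}, $\Phi_\omega(A_j;g)\leq e^{C\epsilon_j}\Psi_j$ for $\omega\geq c_0\tau_j$.

Write $\Phi_\omega$ for $\Phi_\omega(A_j)$, and let $b\eqdef A_je_j$. The Sherman--Morrison formula gives
\begin{equation}\label{eq:sm}
 \Phi_\omega(A_{j+1}^-;g)\leq\Phi_\omega(A_j;g)+\frac{|\langle g,\Phi_\omega b\rangle|^2}{\omega^3\,e_j^*(A_j^*A_j+\omega^2)^{-1}e_j}.
\end{equation}
Half of the mass of $e_j$ lies on singular values below $C\tau_j$. At the random step, this follows from $|b|\leq C\tau_j$. At an ordinary step, the part of $q$ above $K\tau_j$ has squared norm at most $2\Phi_{K\tau_j}(A_j;r_j)/K\tau_j\leq C\tau_j/K$. So the denominator in \eqref{eq:sm} is at least $c\omega$. Moreover $\Phi_\omega(A_j;b)\leq C\tau_j$ in both cases. It follows that $\Psi_{j+1}\leq C\Psi_j$, and that $\Psi_{i'+1}\leq L\tau_i$. (For $i<j_*$, the latter follows from $|g|\leq L$.)

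We use this crude bound for $j\in\{i'+1,t_0+1,t_1,t_1+1\}$. For any other $j$, step $j-1$ was ordinary and removed no equation. So $h_j=\mu_{j-1}\Phi_{\mu_{j-1}}(A_{j-1})r_{j-1}$. By Cauchy--Schwarz,
\[ y_j\eqdef|\langle g,h_j\rangle|\big/\big(\tau_j^2\sqrt{\Psi_j}\big)\leq C. \]
By \eqref{eq:lm}, $A_{j-1}^*h_j$ is a multiple of $e_{j-1}$. Hence $(A_j^-)^*h_j=0$ and $\Phi_{\omega'}(A_j^-)h_j=h_j/\omega'$. Polarizing Lemma~\ref{lem:flow}, and bounding the Gaussian variable $\langle g,\Phi_\omega\nu_j\rangle$, we get
\begin{equation}\label{eq:memory}
 \langle g,\Phi_\omega r_j\rangle=\langle g,h_j\rangle/\omega'+O\big(\epsilon_j\tau_j\sqrt{\Psi_j}\big).
\end{equation}
For $\omega=\mu_j$, Proposition~\ref{prop:descent} gives $\omega/\omega'\leq1-c\leq\beta^3$, if $\beta$ is close to $1$. So $y_{j+1}\leq\beta y_j+C\epsilon_j$ whenever both sides are defined, and $\sum y_j\leq C$.

With $\mu=\mu_j$, we have the identity
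\[ \sqrt{\tau_j}\,\Phi_\omega b=-\frac{\omega}{\omega^2-\mu^2}\big(\omega\Phi_\omega-\mu\Phi_\mu\big)r_j . \]
Let $\delta\eqdef\sqrt{y_j+\epsilon_j}$. If $|\omega-\mu|\geq c\delta\omega$, then \eqref{eq:memory} gives $|\langle g,\Phi_\omega b\rangle|\leq C\delta\sqrt{\tau_j\Psi_j}$. The same bound holds for the remaining $\omega$, because a relative change $O(\delta)$ in $\omega$ changes $\langle g,\Phi_\omega b\rangle$ by $O(\delta\sqrt{\tau_j\Psi_j})$. Now \eqref{eq:sm} gives $\Psi_{j+1}\leq(1+Cy_j+C\epsilon_j)\Psi_j$. The product of these factors is bounded.
\end{proof}

\section{Newton's method in adapted norms}\label{sec:norms}

The $\gamma$-theory in the Hermitian norm would require a residual smaller, by a power of $n$, than the descent provides. We now define norms in which only logarithms are lost. They are used in the analysis only.

\subsection{Adapted norms}

We consider the \emph{full} system $f:X\oplus W\to\bC^n$, with the matrices $\hat J_t$ for $t\leq t_0$, and the \emph{reduced} system $P_{\bar R}f|_X$, with the matrices $P_{\bar R}\hat J_t$ for $t\leq t_2$. Both systems are square. We write $f$ and $\hat J_t$ in both cases, and $\hat\Phi^t_\omega(g)$ for $\Phi_\omega(\hat J_t;g)$. For $g\in X$, this notation refers to $\hat J_t^*$.

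Fix a time $t\geq j_*$ and a \emph{level} $\mu\in[\tau_t,\ell^{-10}]$. Let $H\eqdef(\hat J_t^*\hat J_t)^{1/2}+\mu$ on $X$, and $H\eqdef(\hat J_t\hat J_t^*)^{1/2}+\mu$ on the target space. On either space, let
\[ \|u\|_+\eqdef|H^{1/2}u|,\qquad\|u\|_-\eqdef|H^{-1/2}u|, \]
and let $\|u\|_{-/B}$ be the distance from $u$ to a subspace $B$ in the second norm. W.o.p.\ $|\hat J_t|\leq L$. The spectral theorem, with a dyadic decomposition, gives
\begin{gather}
 \tfrac12\sup_{\omega\geq\mu}\hat\Phi_\omega^t(g)\leq\|g\|_-^2\leq L\sup_{\omega\geq\mu}\hat\Phi^t_\omega(g),\label{eq:besov}\\
 \|\hat J_tu\|_-\leq\|u\|_+\leq\|\hat J_tu\|_-+\sqrt{2\mu}\,|u|,\label{eq:elliptic}
\end{gather}
and likewise for $\hat J_t^*$. The proof of Proposition~\ref{prop:descent}(i) applies to $\hat J_t$, so $\tr H^{-1}\leq Ln$.

\begin{lemma}\label{lem:norms}
Let $j_*\leq i\leq t$. The following holds w.o.p.
\begin{enumerate}[(i)]
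\item If $g$ is known after step $i$, then $\hat\Phi^t_\omega(g)\asymp\hat\Phi^i_{\omega+\tau_i}(g)$ for all $\omega\geq\tau_t$. In particular, $\|g\|_-$ at time $t$ is at most $L$ times its value at time $i$ and level $\tau_i$. This holds uniformly on a subspace, known after step $i$, of dimension at most $(n\tau_t)^{1/4}$.
\item Let $G$ be a fixed linear combination of values and derivatives of $\hat J$, with column covariance at most $s/n$. Then $\|Gu\|_-\leq L\sqrt{s/\mu}\,\|u\|_+$ for all $u\in X$.
\item If $\mu\geq\tau_i$, the norms at times $i$ and $t$ agree up to a factor $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Apply Lemma~\ref{lem:flow} to each increment of $\hat J$ between $i$ and $t$. The errors are summable, and $\omega$ is replaced by a number of order $\omega+\tau_i$. A net gives uniformity, and \eqref{eq:besov} gives the statement on norms.

(ii) Gaussian regression gives $G=B\hat J_t+B'G'$, where $|B|,|B'|\leq L\sqrt s$ and $G'$ is Gaussian of variance $1$, independent of $\hat J_t$. For the first term, use $|\hat J_tu|\leq L\|u\|_+$. For the second, use (G2).

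(iii) Multiplying $\mu$ by $L$ changes the norms by at most $L$, and the claim is trivial if $\mu\geq1/L$. So by (ii) we may assume that $\hat J_t-\hat J_i$ has norm at most $\frac14$ from $\|-\|_+$ to $\|-\|_-$, at both times. For $\omega\geq\mu$, the inverse of $\left(\begin{smallmatrix}\omega&\hat J_t\\\hat J_t^*&-\omega\end{smallmatrix}\right)$ has norm at most $\sqrt2$ from $\|-\|_-$ to $\|-\|_+$ at time $t$. By a Neumann series, the same inverse with $\hat J_i$ has norm at most $3$. Its diagonal blocks are $\pm\hat\Phi^i_\omega$. We conclude by \eqref{eq:besov}, symmetry in $i$ and $t$, and duality.
\end{proof}

\begin{lemma}\label{lem:compare}
The following holds w.o.p.
\begin{enumerate}[(i)]
\item For the full system at time $t_0$, and the reduced one at times $t>t_0$, every $u\in R_t$ satisfies $\|u\|_+^2\leq L(\mu|u|^2+|A_t^*u|^2/\mu)$. Hence $\Phi_\mu(A_t;g)\leq L\|g\|_-^2$ for all $g$.
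\item Let $B=\ud f(z_{t_0})W$ for the full system at time $t_0$, or $B=S$ for the reduced one at a time $t\geq t_1$. Then $\|u\|_+\leq L(\|\hat J_tu\|_{-/B}+\sqrt\mu|u|)$ for all $u\in X$. Moreover, every $b\in B$ satisfies $|b|^2\leq L\hat\Phi^t_\mu(b)$ in the first case, and $|b|^2\leq L(\mu+\tau_{t_1})\hat\Phi^t_\mu(b)$ in the second.
\item At time $j$ and level $\tau_j$, $\|e_j\|_+\leq L\sqrt{\tau_j}$.
\item At time $t_0$, the norm $\|-\|_+$ on $X$ for the full system is at most $L$ times that for the reduced system.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $\hat J_t^*u=A_t^*u+\sum_{i<t}\langle u,\hat J_te_i\rangle e_i$. By Lemma~\ref{lem:noamp} and \eqref{eq:var},
\[ |\langle u,\hat J_te_i\rangle|^2\leq L\tau_i(\mu|u|^2+|A_t^*u|^2/\mu). \]
By Lemma~\ref{lem:norms}(i), $\|e_i\|_-^2\leq L/\tau_i$. Apply \eqref{eq:elliptic}, then \eqref{eq:var}.

(ii) In the first case $B$ is deterministic. Lemma~\ref{lem:norms}(i), with $i=j_*$, shows that $\hat\Phi_\omega^t(b)$ is within a factor $L$ of $|b|^2/(1+\omega)$. In the second case, (i) gives $\|b\|_+^2\leq L\tau_{t_1}|b|^2$ at time $t_1$ and level $\tau_{t_1}$. So half of the mass of $b$ lies on singular values of $\hat J_{t_1}$ below $L\tau_{t_1}$. By Lemma~\ref{lem:norms}(i), $\hat\Phi^t_\omega(b)$ is within a factor $L$ of $|b|^2/(\omega+\tau_{t_1})$.

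In both cases $\|b\|_-^2\leq L\hat\Phi^t_\mu(b)$, by \eqref{eq:besov}. If $\hat J_tu=g+b$, then \eqref{eq:var} gives $\hat\Phi^t_\mu(b)^{1/2}\leq\sqrt\mu|u|+2\|g\|_-$. Apply \eqref{eq:elliptic}.

(iii) By Proposition~\ref{prop:descent}, $\hat J_jv_j$ is a vector of norm $O(\tau_j^{3/2})$ plus at most two Gaussian vectors of covariance $O(\tau_j^2/n)$, independent of $\hat J$. For $j>t_1$ this holds modulo $S$. By (G1), their sum has norm $\|-\|_-$ at most $L\tau_j$. Apply \eqref{eq:elliptic} or (ii).

(iv) Split $u$ into $O(\ell)$ pieces, on each of which the reduced operator $H$ is of order $\omega$ for some $\omega\geq\mu$. Apply (ii) at level $\omega$ to such a piece $u'$. It gives $\|u'\|_+\leq L\sqrt\omega|u'|$ for the full system. For $\omega>\ell^{-10}$, this bound is trivial.
\end{proof}

\subsection{Regularity in all variables}\label{sec:regularity}

We use the norms in three situations: the full system at $t=t_0$, and the reduced system at $t=t_1$ and at $t=t_2$. Let $S_t\eqdef S$ in the last one, and $S_t\eqdef0$ in the others. In the first one, $L$ may also contain a fixed power of $M$. In all three, $n\tau_t$ exceeds every power of $L$ that we need.

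Let $J\eqdef\ud f(z_t)$. Write a vector of the source space as $v=w+y$, with $w\in X_t$ and $y\perp X_t$, and let
\[ \|v\|\eqdef\|w\|_++\sqrt\mu\,|y|,\qquad[v]^2\eqdef|P_Wy|^2+\sum_{i<t}\tau_i|\langle y,e_i\rangle|^2 . \]

\begin{proposition}\label{prop:reg}
In each situation and at each given level $\mu$, the following holds w.o.p.
\begin{enumerate}[(A)]
\item\label{it:A} $\|\ud^2f(z)(v,v')\|_-\leq\frac L\mu\|v\|\|v'\|$ whenever $|z-z_t|\leq\sqrt\mu$.
\item\label{it:B} $\|Jv\|_-\leq\|v\|+L[v]$, and $\|f(z_t)\|_{-/S_t}\leq L\tau_t$.
\item\label{it:C} Every $g$ is congruent modulo $S_t$ to some $Jw+h$, with $w\in X_t$ and $\|w\|+|h|/\sqrt\mu\leq L\|g\|_-$.
\item\label{it:D} $\|v\|+[v]\leq L\big(\|Jv\|_{-/S_t}+\sqrt\mu|v|\big)$.
\end{enumerate}
\end{proposition}

An old direction $e_i$ has weight $\sqrt\mu$ in the nonlinear estimate \ref{it:A}, but the much larger weight $\sqrt{\tau_i}$ in the linear estimate \ref{it:D}. This gap is what allows us to use it again.

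\begin{proof}
\emph{Proof of \ref{it:A} and \ref{it:B}.} On $\cE$ we have $|\ud^3f|\leq L$. Also $|v|\leq\|v\|/\sqrt\mu$ and $\|g\|_-\leq|g|/\sqrt\mu$. So it suffices to prove \ref{it:A} for $Q\eqdef\ud^2f(z_t)$. On $X_t\times X_t$, $Q$ is Gaussian and independent of $\hat J_t$, and (G2) applies. For unit vectors $y$, $y'$ among the $e_i$ and a basis of $W$, we need
\begin{equation}\label{eq:blocks}
 \|Q(y,w)\|_-\leq L\|w\|_+/\sqrt\mu,\qquad\|Q(y,y')\|_-\leq L,\qquad\|Jy\|_-\leq L[y].
\end{equation}

For $y=e_i$, the first bound follows from \eqref{eq:ideal} and Lemma~\ref{lem:norms}(ii). For the other two, differentiate \eqref{eq:expansion}. This produces vectors $\hat J_je_j$ and $Ge_j$, where $G$ is a first or second derivative of $\hat J(c_{<j})$ at $z_j$. At time $j$ and level $\tau_j$, Lemma~\ref{lem:compare}(iii), \eqref{eq:elliptic} and Lemma~\ref{lem:norms}(ii) give
\[ \|\hat J_je_j\|_-\leq L\sqrt{\tau_j},\qquad\|Ge_j\|_-\leq L . \]
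For $j<j_*$ these bounds are trivial at time $j_*$. They persist at time $t$, by Lemma~\ref{lem:norms}(i). In $Je_i$, each $Ge_j$ has $j>i$ and comes with the factor $c_j=\sqrt{\tau_j}$. The derivatives of $\phi_j$ are Gaussian and independent of $\hat J$, with covariance at most $L\tau_j/n$ at order one and $L/n$ at order two. Summing over $j$ gives \eqref{eq:blocks}.

For $y,y'\in W$, we use Lemma~\ref{lem:frame}. The vectors $Jy$ and $Q(y,y')$ are deterministic, of norm at most $L$, so Lemma~\ref{lem:norms}(i) applies. The map $Q(y,-)|_X$ is a deterministic matrix of norm at most $L$ composed with the frame. Along $(1,z_{t_0})$, it gives a deterministic vector again. On the orthogonal complement, which contains $X_t$, the frame is a uniform isometry independent of $\hat J$, and (G2) applies.

Lastly, $J=\hat J_t$ on $X_t$, and $f(z_t)\equiv h_t+\phi_{t-1}(z_t)$ modulo $S_t$. This completes \ref{it:B}.

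\emph{Proof of \ref{it:C}.} By Lemma~\ref{lem:compare}(i) and \eqref{eq:var}, there is such a decomposition with $\sqrt\mu|w|+|h|/\sqrt\mu\leq L\|g\|_-$. Then \eqref{eq:elliptic}, or Lemma~\ref{lem:compare}(ii), bounds $\|w\|_+$.

\emph{Proof of \ref{it:D}.} The main point is that w.o.p.
\begin{equation}\label{eq:lower}
 \Phi_\mu\big(A_t;J(y+y')\big)\geq[y]^2/L\qquad(y\in V_{t-1},\ y'\in W),
\end{equation}
where $y'=0$ for the reduced system. To prove it, we exhibit randomness in the old columns of $J$ that does not affect the path.

Fix the sequence $(\mu_j)_{j<t}$ in advance. There are at most $n^{31t}$ choices. Condition on the solutions of all the linear systems solved before step $t$. Each system reads $\mathsf Mu=b+\text{seed}$. Given $f$ and the earlier solutions, $u$ has density $|\det\mathsf M|^2\varphi(\mathsf Mu-b)$, where $\varphi$ is the density of the seed. By Bayes' formula, the conditional law of $f|_X$ is its Gaussian law weighted by the product of these densities.

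Let $\pi_i\eqdef c_{i-1}/\sqrt{\tau_{i-1}}-c_i/\sqrt{\tau_i}$, where the first term is $1$ for $i=0$. Let
\begin{equation}\label{eq:factor}
 \mathsf D_t(z)\eqdef\diag\Big(\big((1+\langle z,z_t\rangle)/(1+s_t)\big)^{d_l-2}\Big).
\end{equation}
For vectors $\zeta_0,\dots,\zeta_{t-2}\in\bC^n$, consider the perturbation
\[ \delta f(z)\eqdef\mathsf D_t(z)\sum_{i\leq t-2}\sqrt{\tau_i}\,\pi_i\,c_{i+1}\,\zeta_i . \]
At $z_j$, we have $\pi_i=1$ if $i=j$ and $\pi_i=0$ otherwise, while $c_{j+1}=0$. So $\delta f(z_j)=0$ for $j\leq t$. On $X_j$, the derivative of $\delta f$ at $z_j$ is $\sqrt{\tau_j}\mathsf D_t(z_j)\zeta_je_{j+1}^*$ for $j\leq t-2$, and zero for $j=t-1,t$.

Restrict the $\zeta_i$ to the orthogonal complement $E_0$ of the vectors $\mathsf D_t(z_j)\Omega_jp_j$, where $p_j$ comes from \eqref{eq:lm}, and of $\mathsf D_t(z_{t_1})S$ if $t=t_2$. Since $q_j\perp e_{j+1}$, the perturbation changes no $\mathsf Mu-b$, and it does not change $A_t$. So, given $f$ modulo these perturbations, $\zeta$ has a Gaussian density multiplied by $\prod|\det\mathsf M|^2$. Each $A_j$ changes by a matrix of rank one, so this product is a polynomial of degree at most $5t$.

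The Weyl norm is submultiplicative and $\xi_l''(s_t)\geq\frac12$. Hence the perturbation of $F$ has squared norm at most $4D^2\sum|\zeta_i|^2$. The Gaussian density of $\zeta$ thus has covariance at least $1/Ln$. Under this density, write $\zeta$ as a Gaussian matrix $G$ of variance $1/L$, with columns in $E_0$, plus an independent term, and condition on the latter.

For $i\leq t-2$, and with $\zeta_{t-1}\eqdef0$, the perturbation changes $Je_i/\sqrt{\tau_i}$ by
\[ \sqrt{\tau_{i+1}/\tau_i}\,\big(\sqrt{\tau_{i+2}/\tau_i}\;\zeta_{i+1}-\zeta_i\big). \]
The inverse of this bidiagonal transformation has norm at most $2t\leq L$. Therefore $Jy=By+GB'y$ on $V_{t-1}$, for fixed matrices $B$ and $B'$ with $|B'y|\geq[y]/L$.

Assume \eqref{eq:count} for $A_t$ and $\omega=\mu$. Let $E$ be the part of the corresponding spectral space that lies in $E_0$ and is orthogonal to $JW$ and to the range of $B$. Then $\dim E\geq cn\mu$, $\Phi_\mu(A_t)\geq cP_E/\mu$ and $P_EJ(y+y')=P_EGB'y$. By (G3), \eqref{eq:lower} fails with probability at most $e^{-cn\mu}$ under the Gaussian density. By Cauchy--Schwarz and (G4), it fails with probability at most $C^te^{-cn\mu/2}$ under the weighted one. Since $n\mu\geq ck_2$ is much larger than $t\ell$, the union bound over $(\mu_j)$ proves \eqref{eq:lower}.

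Now let $v=w+y$ and $\Delta\eqdef\|Jv\|_{-/S_t}+\sqrt\mu|v|$. By Lemma~\ref{lem:compare}(i) and \eqref{eq:var}, $\Phi_\mu(A_t;Jy)\leq L\Delta^2$. We bound $[v]$ one component at a time, using \ref{it:B} to subtract those already bounded. The component along $e_{t-1}$ contributes at most $C\Delta$, since $\tau_{t-1}\leq C\mu$. The component in $V_{t-1}$ is bounded by \eqref{eq:lower}. The component in $W$ is bounded by Lemmas~\ref{lem:frame} and~\ref{lem:compare}(ii), since $\Phi_\mu(A_{t_0})\geq\Phi_\mu(\hat J_{t_0})$. So $[v]\leq L\Delta$. By \ref{it:B}, $\|\hat J_tw\|_{-/S_t}\leq L\Delta$. Then \eqref{eq:elliptic}, or Lemma~\ref{lem:compare}(ii), bounds $\|w\|_+$.
\end{proof}

\subsection{A correction step}

Take $\mu\eqdef n\tau_t^2$ in one of the three situations. Assume \ref{it:A}--\ref{it:D} with a fixed $L$, and compute in the target space modulo $S_t$. Let $Z\supseteq X_t$ and $Z'\perp Z$ be spaces of variables. For $x\in z_t+Z$, let $\tilde J$ be equal to $\ud f(x)$ on $Z$ and to $J$ on $Z'$.

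If $\|x-z_t\|\leq2\mu/L^3$, then \ref{it:A} gives $\|(\ud f(x)-J)v\|_-\leq2\|v\|/L^2$. So \ref{it:C} and \ref{it:D} hold for $\ud f(x)$ and for $\tilde J$, with $2L$ in place of $L$. For \ref{it:C}, this uses a Neumann series.

Let $P$ be the orthogonal projector on $(S_t+JZ')^\perp$. Given $g$, let $w\eqdef(P\tilde J|_Z)^\dagger Pg$, let $y\in Z'$ solve $\tilde J(w+y)\equiv g$, and let $\cT g\eqdef w+y$. The \emph{correction} of $x$ is the result $x'$ of $\lceil\ell^2\rceil$ iterations of $z\mapsto z-\cT f(z)$, starting from $x$.

\begin{lemma}\label{lem:chord}
Let $\Gamma\geq\max(L,n\mu)$. Assume that
\begin{enumerate}[(a)]
\item $\|x-z_t\|\leq\mu/L^3$, and $[y]\geq\Gamma^{20}\sqrt\mu|y|$ for all $y\in Z'$;
\item $P\tilde J|_Z$ maps onto $(S_t+JZ')^\perp$, with pseudo-inverse of norm at most $\Gamma n$;
\item $f(x)\equiv g_0+Jy_0$, with $y_0\in Z'$ and $\|g_0\|_-\leq\Gamma^{-20}\mu$.
\end{enumerate}
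Then $|P_{S_t^\perp}f(x')|\leq n^{-20}$, $\|x'-x\|\leq\Gamma^{-12}\mu$ and $[x'-x]\leq2\Gamma^2\mu$. Moreover, every $g$ is congruent to $\ud f(x')v$ for some $v$ with $\|v\|+[v]\leq2\Gamma^5\|g\|_-$.
\end{lemma}
\begin{proof}
By \ref{it:C} and (b), the vector $w$ in the definition of $\cT g$ satisfies $\sqrt\mu|w|\leq2L(1+\Gamma n\mu)\|g\|_-$. In \ref{it:D}, assumption (a) lets us absorb the term $\sqrt\mu|y|$ in the left-hand side. Thus
\begin{equation}\label{eq:rightinv}
 \|\cT g\|+[\cT g]\leq\Gamma^5\|g\|_-,\qquad\|(\ud f(x)-\tilde J)\cT g\|_-\leq\sqrt\mu|y|\leq\Gamma^{-15}\|g\|_- .
\end{equation}
By Taylor's formula, \ref{it:A} and \ref{it:B}, we have $\|\tilde J(x-z_t-y_0)\|_{-/S_t}\leq3\mu$. So \ref{it:D} gives $[y_0]\leq\Gamma^2\mu$, and then $\|y_0\|\leq\Gamma^{-18}\mu$.

The first iteration moves $x$ by $-y_0-\cT g_0$, of norm at most $2\Gamma^{-15}\mu$. It leaves a residual of norm at most $2\Gamma^{-18}\mu$. On the ball $\|z-x\|\leq\Gamma^{-12}\mu$, \ref{it:A} and \eqref{eq:rightinv} show that $\ud f(z)\cT$ is within $\frac12$ of the identity modulo $S_t$. So each later iteration halves the residual, and the iterates stay in this ball. All claims follow.
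\end{proof}

\section{Average complexity for random dense polynomial systems}\label{sec:complexity}

Section~\ref{sec:round} combines the descent and the corrections into an attempt that succeeds with probability $\ell^{-C}$. Section~\ref{sec:implementation} bounds its cost, and \S\ref{sec:main} concludes.

\subsection{One round}\label{sec:round}

\begin{algo}[Round]\label{algo:round}
\emph{Input:} $F$ and $W$. \emph{Output:} an accepted point, or failure.

Run Algorithm~\ref{algo:descent} until $S$ is chosen. Continue it $M$ times with independent seeds. In each of these \emph{branches}, apply three corrections in turn, starting from $z_{t_4}$:
\begin{enumerate}[(1)]
\item with $t=t_2$, $Z=X_{t_2}$ and $Z'=U$, giving $x'$;
\item with $t=t_1$, $Z=X$ and $Z'=0$, giving $x''$;
\item with $t=t_0$, $Z=X$ and $Z'=W$, giving $z$.
\end{enumerate}
Accept $z$ if $|z|\leq\sqrt{s_\infty}+\ell^{-5}$, $|f(z)|\leq n^{-20}$ and $\|\ud f(z)^{-1}\|_\Frob\leq n^2$, for the full system.
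\end{algo}

\begin{proposition}\label{prop:round}
Given the past, a round accepts a point with probability at least $\ell^{-C}$.
\end{proposition}
\begin{proof}
The w.o.p.\ statements of \S\ref{sec:norms} hold for all $M=n^{o(1)}$ branches at once. We use them in Steps 1, 2 and 4, but do not condition on them in Step 3. Call a branch \emph{complete} if it satisfies the conclusions of Proposition~\ref{prop:descent} and Lemma~\ref{lem:last}. Write $\tau\eqdef\tau_{t_1}$.

\emph{Step 1. The first correction works in a complete branch.} We use the norms at time $t_2$ and level $\mu=n\tau_{t_2}^2$. We claim that, for $t_2\leq j\leq t_4$, $f(z_j)$ is congruent modulo $S+JU$ to some $g_j$ with $\|g_j\|_-\leq\sqrt{\mu\tau_j}$. This holds for $j=t_2$, by \ref{it:B}. Modulo $S+JU$, the vector $f(z_j)+\ud f(z_j)v_j$ has Hermitian norm $O(\tau_j^{3/2})$. So \ref{it:D}, for the matrix $\tilde J$ at $z_j$, gives $\|v_j\|\leq CL\sqrt{\mu\tau_j}$. Then \ref{it:A} gives
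\[ \|g_{j+1}\|_-\leq C\tau_j^{3/2}/\sqrt\mu+CL^3\tau_j\leq\sqrt{\mu\tau_{j+1}}. \]
The sum of the $\|v_j\|$ is at most $CL\mu/\sqrt{k_2}\leq\mu/L^3$, which justifies the use of \ref{it:A} and \ref{it:D} throughout the induction.

Since $k_1=k_2^{100}$ and $k_4=1/k_1$, Lemma~\ref{lem:chord} applies with $\Gamma=k_2^2$. Its assumption (b) comes from Lemma~\ref{lem:last}. We obtain $x'=z_{t_1}+w+y$, with $w\in X_{t_1}$, $y\in U$ and
\begin{equation}\label{eq:wy}
 [y]\leq2k_2^6/n,\qquad|w|\leq C\sqrt\tau,\qquad\langle w,e_{t_1}\rangle=\sqrt\tau,\qquad\|w\|_+\leq L\tau .
\end{equation}
The last norm is taken at time $t_1$ and level $\tau$. Indeed, $w$ is the sum of the $v_j$ for $t_1\leq j<t_2$ and of a vector of norm at most $\mu$ at time $t_2$. Lemmas~\ref{lem:compare}(iii) and~\ref{lem:norms}(iii) bound each term.

\emph{Step 2. The equations in $S$.} Condition on the descent up to the choice of $S$. Consider the polynomial maps $\mathsf D_{t_1}(z)\Pi(P_{X_{t_1}}z)$, with $\mathsf D$ as in \eqref{eq:factor} and $\Pi$ a quadratic form on $X_{t_1}$ with values in $S$. Let $g$ be the projection of $f|_X$ on this space, orthogonal for the inner product that defines its Gaussian law. Let $\Pi$ be the form of $g$. Let $\cG$ be the information given by the descent so far and by $f|_X-g$. Then $\Pi$ is centered Gaussian given $\cG$.

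Let $Q\eqdef\ud^2f(z_{t_1})$. The maps $\mathsf D_{t_1}\Pi$, with $\Pi$ taking arbitrary values in $\bC^n$, represent the entries of $Q$ on $X_{t_1}\times X_{t_1}$. The rows of $Q$ there have variances proportional to $\xi_l''(s_{t_1})=1-O(D\tau)$. Therefore
\[ \bE\big[\Pi(w)\Pi(w')^*\big]=\tfrac1{2n}\langle w,w'\rangle^2\Lambda,\qquad\Pi(w)=\tfrac12P_SQ(w,w)+O(L\tau|w|^2), \]
for a fixed operator $\Lambda=I+o(1)$ on $S$.

Until it reaches $x'$, a branch stays in the hyperplane $\langle z,z_{t_1}\rangle=s_{t_1}$ and uses only derivatives along it. There $\mathsf D_{t_1}=I$, so $g$ takes values in $S$, which the branch ignores. Hence $x'$, the completeness of the branch, and the vector
\[ \gamma\eqdef P_Sf(x')-\Pi(w) \]
depend only on $\cG$ and on the seeds of the branch. Call a branch \emph{admissible} if it is complete, $x'$ is defined, $|w|\leq C\sqrt\tau$ and $|\gamma|\leq C\tau\sqrt{k/n}$.

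We claim that a branch is admissible with probability at least $\frac12$. Expand $P_Sf(x')$ at $z_{t_1}$, using the norms at time $t_1$ and level $\tau$. By Lemma~\ref{lem:compare}(i), $|P_Su|\leq L\sqrt\tau\|u\|_-$.
\begin{itemize}
\item The constant term is $P_S\nu_{t_1}$. It is at most $C\tau\sqrt{k/n}$ with probability $0.99$.
\item The term linear in $w$ vanishes, because $A_{t_1}^*S=0$.
\item The terms of order at most three that contain $y$ are at most $L\sqrt\tau[y]$. This follows from \ref{it:A}, \ref{it:B}, \eqref{eq:wy}, $|\ud^3f|\leq L$ and $\sqrt\tau|y|\leq[y]$.
\item The cubic term in $w$ is Gaussian and independent of $S$ and $\hat J_{t_1}$. By (G2) it is at most $L\tau^2$, uniformly for $\|w\|_+\leq L\tau$.
\item The remainder of order four is at most $L\tau^2$.
\end{itemize}
Both $L\sqrt\tau[y]$ and $L\tau^2$ are $o(\tau/\sqrt n)$. This proves the claim.

\emph{Step 3. Some branch is lucky.} Let $\cK$ be the space of all $v\in X$ with $\ud f(x')v\in S$, for the reduced system. Call $\cK$ \emph{transverse} if it has dimension $k$ and if $|P_{X_{t_1}\cap w^\perp}v|\geq c|v|$ on $\cK$. Call an admissible branch \emph{lucky} if
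\begin{equation}\label{eq:luck}
 |P_Sf(x')|\leq k_1^{-60}\tau/\sqrt n
\end{equation}
and if, in case $\cK$ is transverse, $\ud f(x')|_\cK$ has least singular value at least $\ell^{-1}\sqrt{\tau/n}$.

Let $\mathcal V\eqdef k_1^{-120k}/k!$, so that $\log(1/\mathcal V)=O(\log^2\ell)$. Fix $\cG$ and the seeds of an admissible branch. By the bound on $\gamma$, \eqref{eq:luck} has probability at least $C^{-k}\mathcal V$. Fix also $\Pi(w)$. This determines $\cK$, while $\ud\Pi(w)$ remains Gaussian on $X_{t_1}\cap w^\perp$, with variance of order $\tau$. By (G3), the second condition then has probability at least $\frac12$.

Let $p$ be the probability, over its seeds only, that a branch is lucky. With probability at least $\frac14$, $\cG$ is such that a branch is admissible with conditional probability at least $\frac14$. Then $\bE[p\mid\cG]\geq C^{-k}\mathcal V$.

Consider two independent admissible branches, with vectors $w$ and $w'$. The random step $e_{t_1}$ of the first is independent of $w'$. So \eqref{eq:spread} and \eqref{eq:wy} give $|\langle w,w'\rangle|\leq(1-c)|w||w'|$, w.o.p. In that case, the correlation of $\Pi(w)$ and $\Pi(w')$ is bounded away from $1$, and both branches satisfy \eqref{eq:luck} with probability at most $C^k\mathcal V^2$. As $\mathcal V=n^{-o(1)}$, we get $\bE[p^2\mid\cG]\leq C^k\mathcal V^2$.

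By the Paley--Zygmund inequality, $p\geq C^{-k}\mathcal V$ with probability at least $C^{-k}\geq\ell^{-C}$. On this event $Mp\to\infty$, so some branch is lucky with probability $1-o(1)$.

\emph{Step 4. A lucky branch is accepted.} Use the norms of Step 1. By Lemma~\ref{lem:chord}, $\ud f(x')$ is surjective modulo $S$, so $\dim\cK=k$. For $v\in\cK$, \ref{it:D} gives $[v]\leq2L\sqrt\mu|v|$. So the projection of $v$ on $V_{t_1+1}$ is $o(|v|)$. A fixed fraction of $w$ lies along $e_{t_1}$, so $\cK$ is transverse.

Given $u\in\bar R$, Lemma~\ref{lem:chord} provides $v$ with $|v|\leq k_1n|u|$ and $b\eqdef u-\ud f(x')v\in S$. By \ref{it:A} and \ref{it:B}, $\|b\|_-\leq k_1\sqrt n|u|$. By Lemma~\ref{lem:compare}(ii), $|b|\leq k_1^2|u|$. Since the branch is lucky, $b$ has a preimage in $\cK$ of norm at most $k_1^2n|u|$. Therefore $|\ud f(x')^{-1}|\leq k_1^3n$.

Lemma~\ref{lem:chord} now applies to the second correction, with $\Gamma=k_1^3$. Assumption (a) follows from \eqref{eq:wy}, and (c) from \eqref{eq:luck}. At $x''$, the reduced system has residual at most $n^{-20}$ and inverse Jacobian of norm at most $k_1^Cn$.

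For the third correction, take $\Gamma=k_0^2$ and $\mu=n\tau_{t_0}^2$. Only the bound on $\|x''-z_{t_0}\|$ remains to be checked. The vector $x''-z_{t_0}$ is the sum of the $v_j$ for $t_0\leq j<t_1$ and of $x''-z_{t_1}$. The latter has norm at most $k_1^2/n$ in the norm of the second correction. Lemmas~\ref{lem:compare}(iii) and~\ref{lem:norms}(iii) bound the component in $X_{t_0}$ of each term in the reduced norm at time $t_0$. Lemma~\ref{lem:compare}(iv) then gives $\|x''-z_{t_0}\|\leq L\sqrt{\mu\tau_{t_0}}\leq CL\mu/\sqrt{k_0}$, which is enough. So $|f(z)|\leq n^{-20}$ and $|\ud f(z)^{-1}|\leq2\Gamma^5/\mu=n^{1+o(1)}$, and $z$ is accepted.
\end{proof}

\subsection{Implementation details, complexity}\label{sec:implementation}

Coppersmith (1982) showed that an $m^{10}\times m$ matrix can be multiplied by an $m\times m^{10}$ matrix with $m^{20}(\log m)^{O(1)}$ arithmetic operations. Williams (2014) gives a uniform implementation and uses it to evaluate a polynomial at many points. We use it in the same spirit.

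\begin{lemma}\label{lem:batch}
The values of $F$ and $\ud F$ at $M$ points can be computed with $N(\log M)^{O(1)}$ operations.
\end{lemma}
\begin{proof}
Split the variables into halves $x'$ and $x''$. Write $F_l$ as a sum of bilinear expressions $u_i(x)^{\mathsf T}B_iu_i'(x)$, for $0\leq i\leq d_l$. For $0<i<d_l$, the vectors $u_i$ and $u_i'$ list the monomials of degree $i$ in $x'$ and of degree $d_l-i$ in $x''$. For the two parts of $F_l$ that involve one half only, they list the monomials of degrees $1$ and $d_l-1$ in that half. Every $B_i$ has both sides at least $n/2\geq M^{10}$, and these matrices have $O(\binom{n+d_l}n)$ entries in all.

The sum of the values of $F_l$ at the points $x_1,\dots,x_M$ is obtained by pairing each $B_i$ with $\sum_\alpha u_i(x_\alpha)u'_i(x_\alpha)^{\mathsf T}$. We compute this product by blocks of size $M^{10}$, with Coppersmith's algorithm. By Baur and Strassen (1983), the gradient of the sum with respect to all the points costs a constant factor more. It consists of the $\ud F_l(x_\alpha)$, and Euler's relation gives the values.
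\end{proof}

\begin{proposition}\label{prop:small}
If $D\leq\ell^2$, there is an algorithm of cost $O(N\ell^C)$ that finds a certified point w.o.p.
\end{proposition}
\begin{proof}
With $C$ as in Proposition~\ref{prop:round}, run up to $\ell^{C+2}$ rounds. In each, let $W$ be the span of all points at which earlier rounds evaluated $F$ or $\ud F$. Then $\dim W\leq M^2$. These evaluations involve only coefficients of degree at most $1$ in $W^\perp$. By induction on the number of evaluations, the other coefficients keep their Gaussian law.

The event $\cE$ fails with probability $O(e^{-cn})$. By Markov's inequality, w.o.p.\ its conditional probability is at least $1-e^{-\sqrt n}$ at the start of every round. By Proposition~\ref{prop:round}, some round accepts a point w.o.p. On $\cE$, Newton's iteration for $f$ converges quadratically from an accepted point, since $|\ud^2f|\leq L$. After $O(\log\log N)$ steps, the normalized point $x_0+z$ satisfies \eqref{eq:test}.

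A round has $O(\ell^{23})$ stages, and we run its branches in lockstep. Each stage needs one call to Lemma~\ref{lem:batch}. It also needs, in each branch, $\ell^{O(1)}$ products of matrices and inversions of positive definite matrices of size $O(n)$. With the algorithm of Strassen (1969), these cost $Mn^{2.81}\ell^{O(1)}=o(N)$ in all. The frame costs $O(n^3)=O(N)$.
\end{proof}

\subsection{Gaussian random systems}\label{sec:main}

\begin{theorem}[Main result]\label{thm:main}
There are an absolute constant $C$ and a randomized algorithm with the following property. For all $n\geq1$ and all degrees $2\leq d_1,\dots,d_n\leq D$, on a Kostlan random system $F$, the algorithm terminates almost surely and outputs an approximate zero of $F$, with
\[ O\big(N\log^C(nD)\big) \]
operations on average.
\end{theorem}
\begin{proof}
Run the algorithm of Proposition~\ref{prop:large} or that of Proposition~\ref{prop:small}, according to the size of $D$. It has the required average cost. It fails with probability at most $(nD)^{-A}$, where $A$ is a constant of our choice.

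If it fails, sample a new start system $G$. Run $\mathrm{NC}(C\sqrt{\log D})$ and $\mathrm{NC}(1+\|F\|_W+\|G\|_W)$ in alternation, until one of them finds a certified point. The second terminates almost surely, because the Weyl norm bounds the sup-norm. Every output is certified, hence correct.

Let $K$ and $K'$ be the numbers of steps of these two procedures. Let $\cE'$ be the event that $F$ and $G$ both satisfy the bound of Lemma~\ref{lem:sup}. By Proposition~\ref{prop:nc}, \eqref{eq:kappa}, and the inequalities of Jensen and Hölder,
\[ \bE\big[K^{3/2}\mathbf 1_{\cE'}\big]\leq(nD)^{C'},\qquad\bE\big[K'^{5/4}\big]\leq N^{C'}, \]
where $C'$ does not depend on $A$. By Hölder's inequality again, the average number of extra steps is
\[ O\big((nD)^{2C'/3-A/3}+N^{4C'/5-A/5}\big). \]
This is bounded when $A\geq4C'$, and each step costs $O(N)$.
\end{proof}

\section*{References}
\begingroup\small\parindent=-1.5em\leftskip=1.5em\parskip=1pt

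D. Armentano, C. Beltrán, P. Bürgisser, F. Cucker and M. Shub (2016). Condition length and complexity for the solution of polynomial systems. \emph{Found. Comput. Math.} 16.

W. Baur and V. Strassen (1983). The complexity of partial derivatives. \emph{Theoret. Comput. Sci.} 22.

C. Beltrán and L. M. Pardo (2009). Smale's 17th problem: average polynomial time to compute affine and projective solutions. \emph{J. Amer. Math. Soc.} 22.

C. Beltrán and L. M. Pardo (2011). Fast linear homotopy to find approximate zeros of polynomial systems. \emph{Found. Comput. Math.} 11.

P. Bürgisser and F. Cucker (2011). On a problem posed by Steve Smale. \emph{Ann. of Math.} 174.

P. Bürgisser and F. Cucker (2013). \emph{Condition: The Geometry of Numerical Algorithms}. Springer.

P. Bürgisser, F. Cucker and P. Lairez (2023). Rigid continuation paths II. Structured polynomial systems. \emph{Forum Math. Pi} 11.

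D. Coppersmith (1982). Rapid multiplication of rectangular matrices. \emph{SIAM J. Comput.} 11.

F. Cucker, A. A. Ergür and J. Tonelli-Cueto (2022). Functional norms, condition numbers and numerical algorithms in algebraic geometry. \emph{Forum Math. Sigma} 10.

S. Janson (1997). \emph{Gaussian Hilbert Spaces}. Cambridge University Press.

A. R. Jones, K. Lee and J. I. Rodriguez (2026). Rigid homotopies for zero dimensional Waring structured polynomial systems. arXiv:2605.04302.

P. Lairez (2017). A deterministic algorithm to compute approximate roots of polynomial systems in polynomial average time. \emph{Found. Comput. Math.} 17.

P. Lairez (2020). Rigid continuation paths I. Quasilinear average complexity for solving polynomial systems. \emph{J. Amer. Math. Soc.} 33. arXiv:1711.03420.

K. Levenberg (1944). A method for the solution of certain non-linear problems in least squares. \emph{Quart. Appl. Math.} 2.

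D. W. Marquardt (1963). An algorithm for least-squares estimation of nonlinear parameters. \emph{J. Soc. Indust. Appl. Math.} 11.

A. Montanari and E. Subag (2023). Solving systems of random equations via first and second-order optimization algorithms. arXiv:2306.13326.

A. Montanari and E. Subag (2024). On Smale's 17th problem over the reals. arXiv:2405.01735.

A. Montanari and E. Subag (2026). Tight Lipschitz hardness for solving random polynomial equations. arXiv:2611.28390.

M. Shub and S. Smale (1993). Complexity of Bézout's theorem I. Geometric aspects. \emph{J. Amer. Math. Soc.} 6.

S. Smale (1998). Mathematical problems for the next century. \emph{Math. Intelligencer} 20.

P. von Soosten and S. Warzel (2019). Random characteristics for Wigner matrices. arXiv:1906.10677.

V. Strassen (1969). Gaussian elimination is not optimal. \emph{Numer. Math.} 13.

E. Subag (2021). Following the ground states of full-RSB spherical spin glasses. \emph{Comm. Pure Appl. Math.} 74.

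R. Vershynin (2018). \emph{High-Dimensional Probability}. Cambridge University Press.

R. Williams (2014). Nonuniform ACC circuit lower bounds. \emph{J. ACM} 61.

\endgroup
\end{document}
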